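\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\La}{\Lambda}

\begin{document}
\title{Growth of independent DLA islands in a deposited film:\\
island density, island shapes and the scattering peak}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}

Dendritic islands such as those of Au on Ru(001) are studied in the standard lattice model in which atoms land with a small flux $F$, diffuse, and stick irreversibly on contact. No seeds are inserted and no mean-field approximation is made. Up to logarithmic factors, the island density at coverage $\theta$ is proved to be $(F\theta)^{1/3}$ for $F^{1/2}\le\theta\le F^{1/11}$, and its maximum to lie between $F^{4/11}$ and $F^{1/3}$. For $\theta=F^{\alpha}$ with $4/17<\alpha<1/2$, all but a vanishing fraction of the islands are shown to coincide, atom by atom, with independent diffusion-limited aggregation (DLA) clusters. The scattering intensity is proved to have a peak at non-zero wavenumber, which survives at every fixed coverage with a contrast of at least $F^{-2/11}$, again up to logarithms.

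\bigskip

Gold evaporated on Ru(001) at room temperature gathers into many dendritic islands one atom high. Their measured fractal dimension, $1.72\pm0.07$ \cite{Hwang}, is close to that of diffusion-limited aggregation (DLA) \cite{WS}. Canessa and Calmetta \cite{CC} imitated this growth by simulating 13 clusters around seeds placed by hand (DLA with several seeds goes back to Ref.~\cite{WM}). They found $d_f\approx1.70$ for each island. By analogy with precipitate growth, they also predicted a main peak in the scattering intensity.

The model that has since become standard has no seeds. Atoms land everywhere, and islands nucleate where diffusing atoms meet \cite{Tang,AFL,BC,Jensen}. Simulations of it show DLA-like islands and the diffraction ring known from experiment \cite{Henzler}; see Ref.~\cite{ETB} for a review. Rate equations give an island density proportional to $F^{1/3}$, where $F$ is the ratio of the flux to the hopping rate. For fractal islands a scaling argument \cite{VPTW} gives a maximal density $F^{\chi}$ with $\chi=2/(4+d_f)$. To our knowledge none of these statements has been proved for this model. The closest rigorous work, by Georgiou and Wade \cite{GW}, treats point islands on an interval and leaves planar substrates and extended islands as open problems. For a single DLA cluster of $n$ atoms, Kesten \cite{Kesten} proved that the radius is $O(n^{2/3})$. Dembo and Junge \cite{DJ} recently proved that its boundary has size of order $n$, but the only known bounds on the dimension are still $3/2\le d_f\le2$.

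In this letter we prove three results for the full many-island process. First, $1/3\le\chi\le4/11$, an interval of width $0.03$ which contains the predicted value $0.35$. Second, over a range of island sizes that grows as a power of $1/F$, almost all islands are exactly independent DLA clusters. In that range this replaces the numerical agreement of one exponent in Ref.~\cite{CC} by the agreement of entire growth histories. Third, the scattering peak exists, both before and after the islands meet.

The substrate is an initially empty $M\times M$ square lattice with periodic boundaries, where $F^{-1}\le M\le F^{-A}$ and $A$ is fixed but arbitrary. Each vacant site receives an atom at rate $F$. An atom with no occupied nearest neighbour is {\em free}, and jumps at rate 1 to a uniformly chosen neighbour. An atom with an occupied neighbour is {\em frozen} for ever. The {\em islands} are the connected components of frozen atoms. At time $t$ the dose is $\theta=Ft$, and the number of vacant sites is binomial with parameters $M^2$ and $e^{-\theta}$. A small dose is therefore essentially the coverage. We write $N(\theta)$ for the number of islands per site.

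Throughout, $F$ is small and $\La=\ln(1/F)$. Positive constants $c,C$ do not depend on $F$, $M$ or $\theta$. We write $a\lesssim b$ if $a\le\La^{C}b$, and $a\asymp b$ if this holds in both directions. An event holds {\em with overwhelming probability} (w.o.p.) if it fails with probability $O(F^p)$ for every $p$. Polynomially many such events may be intersected. Powers of $\La$ have not been optimized.

The island spacing and the island mass at time $t$ will turn out to be
\begin{equation}
\ell=\ell_t=\big(F\max\{\theta,F^{1/2}\}\big)^{-1/6},\qquad m=m_t=\theta\ell^2 .
\end{equation}
Note that $\ell_t$ is non-increasing, $\ell_{t/2}^2\le2\ell_t^2$ and $F\ell_t^4\le1$. For $t\ge t_0=F^{-1/2}$ one has
\begin{equation}\label{scales}
F\ell^4=\frac1m,\quad t=m^2\ell^2,\quad
F\!\int_0^t\!\ell_s^2\,ds\le\frac{3m}2,\quad
F^2\!\int_0^t\!\ell_s^4\,ds\le\frac3{\ell^{2}} .
\end{equation}
We also put
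\begin{equation}
\theta_*=\La^{-200}F^{1/11},\qquad r=\La^{47}m^{2/3}.
\end{equation}
Since $m^{2/3}/\ell=(\theta/F^{1/11})^{11/18}$, we have $r\le\La^{-75}\ell$ for $F^{1/2}\le\theta\le\theta_*$.

We use four known facts about the planar simple random walk with jump rate 1. They are needed only on scales much smaller than $M$, where the periodicity plays no part. The disc of centre $z$ and radius $a$ is written $B(z,a)$.

\begin{itemize}
\item[(W1)] The walk moves further than $\La\sqrt s$ within time $s\ge\La^2$ with probability at most $Ce^{-c\La^2}$. The same bound holds for staying in a disc of radius $a\ge1$ for a time $\La^2a^2$ \cite{LL}.
\item[(W2)] Started in $B(z,a)$, with $a\ge2$, the walk hits $z$ by time $a^2$ with probability at least $c/\La$. The same bound holds for hitting $z$ before leaving $B(z,2a)$ \cite{LL}.
\item[(W3)] Suppose that a connected set $\Gamma$ meets both $B(z,a)$, with $a\ge1$, and the complement of $B(z,b)$. Then the walk from $z$ leaves $B(z,b)$ without hitting $\Gamma$ with probability at most $C(a/b)^{1/2}$. This is the Beurling estimate \cite{Beurling}.
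\item[(W4)] If $\Gamma\subset B(z,a)$ and the walk starts at distance $d\ge8a$ from $z$, it first hits $\Gamma$ at $x$ with probability $\omega(x)[1+O((a/d)\ln(d/a))]$. Here $\omega$ is the harmonic measure of $\Gamma$ from infinity (Theorem 2.1.3 of Ref.~\cite{Lawler}).
\end{itemize}

We also use the multivariate Mecke formula \cite{LP}. It says that the expected sum over $k$-tuples of distinct points of a Poisson process is an integral against the $k$-fold product of the intensity, with the remaining points forming an independent copy of the process.

We begin with the number and the size of the islands.

\begin{theorem}\label{density}
Let $F^{1/2}\le\theta\le\theta_*$. W.o.p.,
\begin{equation}\label{N}
c\La^{-6}(F\theta)^{1/3}\le N(\theta)\le C\La^{21}(F\theta)^{1/3},
\end{equation}
and every island has at most $\La^{13}m$ atoms and diameter at most $r$. Moreover, w.o.p.,
\begin{equation}\label{Nmax}
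F^{4/11}\lesssim\max_{\theta\ge0}N(\theta)\lesssim F^{1/3}.
\end{equation}
The number of islands per site that ever nucleate obeys the same bounds as in Eq.~(\ref{Nmax}).
\end{theorem}

To prove this we embed the atoms in a gas of non-interacting walkers. Let {\em ghosts} land at rate $F$ on every site, vacant or not, and perform independent walks for ever. A ghost that lands on a vacant site brings an atom, which follows it until the atom freezes. A ghost that lands on a frozen atom carries nothing. A ghost that lands on a free atom takes that atom over from its previous ghost. This produces the correct dynamics, and the ghosts with their trajectories form a Poisson process.

Call a ghost {\em active} at time $t$ if its age is at most
\begin{equation}
\tau_t=\La^{10}\ell_t^2 .
\end{equation}
A ghost that lands at time $s$ is active during an interval of length at most $\tau_s$. The ghosts active at time $t$ form a Poisson field of density at most $F\tau_t$.

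A {\em collision} occurs when an atom arrives, by a jump or a landing, next to a free atom. The atoms that freeze in a collision, of which there are at most five, are called {\em nuclei}. A collision that creates a new island is a {\em birth}.

\begin{lemma}\label{gas}
W.o.p.\ the following hold for all $t\le\La/F$, with $t\ge t_0$ in {\rm(a)} and {\rm(c)}.
\begin{itemize}
\item[\rm(a)] Every site is within distance $\La^3\ell_t$ of a frozen atom.
\item[\rm(b)] Every free atom is carried by an active ghost.
\item[\rm(c)] Every disc of radius $\ell_t$ has seen at most $\La^{21}$ collisions and contains at most $\La^{13}m_t$ atoms.
\item[\rm(d)] In every disc of radius $\ell_t$, at most $\La^{23}$ atoms freeze during $[t-\tau_t-1,t]$.
\end{itemize}
\end{lemma}

\begin{proof}
Each estimate below leaves room for a constant factor. It therefore suffices to treat a fixed site and a fixed time from a grid of unit mesh through $t_0$.

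(a) Divide space into squares of side about $3\La\ell$, and take $\lfloor m^2\rfloor$ disjoint time intervals of length $\ell^2$ in $[0,t]$. Call one of the resulting space-time cells successful if the following three things happen. Exactly two ghosts land in its central square of side about $\ell/2$ during the first half of the interval. During the interval, neither of them leaves the cell or has another ghost land on it. At some moment in the second half they occupy the same site.

The two ghosts cannot both carry free atoms at that moment. So one of them landed on a frozen atom, or its atom has frozen. In either case a successful cell contains a frozen atom.

The first requirement has probability at least $c(F\ell^4)^2=c/m^2$. Given it, the two ghosts are within distance $\ell$ at half time with probability at least $c$. By (W2), applied to their difference, they then meet with probability at least $c/\La$. The second requirement fails with conditional probability $O(e^{-c\La^2}+F\ell^2+\ell^{-2})=o(1/\La)$. Hence a cell is successful with probability at least $c/(m^2\La)$.

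Success depends only on the ghosts that land in the cell, so different cells are independent. A disc of radius $\La^3\ell/2$ contains at least $c\La^4m^2$ cells. All of them fail with probability at most $e^{-c\La^3}$.

(b) Condition on the past at a time $s\ge t_0$ at which (a) holds. By (W2), used $\lfloor\La^3\rfloor$ times, a given ghost avoids the frozen atoms during $[s,s+\La^9\ell_s^2]$ with probability at most $Ce^{-c\La^2}$. So w.o.p.\ no ghost carries a free atom throughout such an interval.

Suppose that a ghost older than $\tau_t$ carries a free atom at time $t$. Then $t>\tau_t$, which forces $t\ge2t_0$. Let $s$ be the first grid time after $t-\tau_t/2$. Then $s\ge t/2\ge t_0$ and $s+\La^9\ell_s^2\le t$, a contradiction.

(c) A {\em contact} is the arrival of one active ghost next to another. At time $s$, contacts occur at a mean rate per site of at most
\begin{equation}\label{contact}
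(F+F\tau_s)\,4F\tau_s\le8F^2\tau_s^2 .
\end{equation}
By Eq.~(\ref{scales}), their expected number in the disc up to time $t$ is $\mu\le C\La^{20}$. When (b) holds, $k$ collisions give $k$ contacts between disjoint pairs of ghosts. By the Mecke formula this has probability at most $\mu^k/k!$, which proves the first bound.

By (W1), w.o.p.\ every ghost stays within $C\La\sqrt a$ of its landing site until age $a$, for all $\La^2\le a\le F^{-2}$. The ghost of an atom in the disc therefore landed, at some time $s\le t$, within $C\La^6\ell_s$ of the centre. The number of such landings is Poisson with mean at most $C\La^{12}m$, by Eq.~(\ref{scales}). This proves the second bound.

(d) The ghost of such an atom landed no earlier than $t-4\tau_t$. This is trivial if $t<4\tau_t$. Otherwise the atom froze after $t/2$, when the age of its ghost was at most $2\tau_t$. It follows that the ghost landed within $C\La\sqrt{\tau_t}$ of the centre. The number of such landings is Poisson with mean at most $C\La^2F\tau_t^2\le C\La^{22}$.
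\end{proof}

The next step adapts Kesten's path counting \cite{Kesten}. The added difficulty is that an island changes while its future atoms are in flight. Part (d) of Lemma~\ref{gas} shows that only the last few sites of a branch can be younger than the next atom to join it.

\begin{lemma}\label{arms}
Let $F^{1/2}\le\theta\le\theta_*$ and $R=\La^{25}m^{2/3}$. W.o.p., at time $t=\theta/F$ every frozen atom is within distance $R$ of a nucleus of its own island.
\end{lemma}

\begin{proof}
A frozen atom that is not a nucleus arrived next to an older frozen atom. Going backwards, we join any frozen site $x_k$ to a nucleus $x_0$ by a lattice path $x_0,\dots,x_k$ with increasing freezing times, in which $x_1,\dots,x_k$ are not nuclei.

Suppose that $|x_k-x_0|>R$ and that the conclusions of Lemma~\ref{gas} hold. Let $j$ be the first index with $|x_j-x_0|\ge R/2$. Put $n=\lfloor R/4\rfloor$ and $h=\lceil\La^{23}\rceil\le n/2$. For $0\le i\le n$ let $y_i=x_{j+i}$, and let $u_i$ be its freezing time. Let $s=\lceil u_0\rceil$, and let $\Gamma$ be the island of $y_0$ at time $s$. Its diameter is at least $R/2$.

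For $h\le i\le n$, part (d) gives $u_{i-h}+1<u_i-\tau_{u_i}$. By (b), the ghost that brings the atom to $y_i$ therefore landed after both $s$ and $u_{i-h}$. It reaches $y_i$ while still active, having avoided the connected set
\[
\Gamma_i=\Gamma\cup\{y_0,\dots,y_{i-h}\}.
\]
These ghosts are distinct, and they arrive in increasing order of $i$.

We now bound the probability of such a configuration of ghosts. Fix an integer $s$ and condition on the past at time $s$. Fix a site $y_0$ whose island $\Gamma$ has diameter at least $R/2$, and one of the $4^n$ lattice paths from $y_0$. The sets $\Gamma_i$ are then deterministic, and the ghosts landing after $s$ are independent of the conditioning.

Let $p_i(v)$ be the largest probability that a walk started at a neighbour of $y_i$ avoids $\Gamma_i$ for a time $v$. Applying (W1) and (W3) with $a=h+1$ and $b=\min\{R/5,\sqrt v/\La\}$ gives
\[
p_i(v)\le C\La^{12}\big(R^{-1/2}+v^{-1/4}\big).
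\]
The walk is reversible. Hence active ghosts that have avoided $\Gamma_i$ arrive at $y_i$, at a time $u\le t$, with mean rate at most
\begin{equation}
F+F\int_0^{\tau_u}p_i(v)\,dv\le C\La^{12}F\tau_uR^{-1/2},
\end{equation}
where we used $\tau_u\ge R^2$. The right-hand side does not depend on $i$. By Eq.~(\ref{scales}), its integral over $[0,t]$ is $\mu\le C\La^{22}mR^{-1/2}\le n/\La$.

Put $n'=n-h+1\ge n/2$. By the Mecke formula, $n'$ distinct ghosts arrive in the prescribed order with probability at most $\mu^{n'}/n'!\le(2e/\La)^{n/2}$. Summing over $s$, $y_0$ and the path gives at most $(t+2)M^2(32e/\La)^{n/2}$. This is smaller than any power of $F$, because $n\ge\La^{24}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}]
An island of diameter larger than $r$ contains a path from the centre of a disc of radius $r$ to its boundary. By Lemmas~\ref{gas}(c) and \ref{arms}, this path is covered by at most $5\La^{21}$ discs of radius $R$. This is impossible, since $5\La^{21}(2R+2)<r$. The bound on the mass now follows from Lemma~\ref{gas}(c).

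Every island contains a birth, so (c) also gives the upper bound in Eq.~(\ref{N}). For the lower bound, take discs of radius $\La^3\ell$ whose centres are at least $4\La^3\ell$ apart. Each contains a frozen atom by (a), and these atoms belong to different islands.

Taking $\theta=\theta_*$ gives the lower bound in Eq.~(\ref{Nmax}). By (c), the number of births per site up to dose $\La$ is $\lesssim F^{1/3}$. At that dose there are w.o.p.\ at most $2FM^2$ vacancies. There are no more free atoms than vacancies, because the right-hand neighbour of a free atom is vacant. So at most $4FM^2$ births can follow.
\end{proof}

We turn to the shapes of the islands. By a DLA process we mean the sequence $D_2\subset D_3\subset\cdots$ in $\mathbb Z^2$ in which $D_2$ is a fixed pair of neighbouring sites, and each new site is drawn from the harmonic measure of the vacant neighbours of the cluster. Up to a rotation, this is the Witten--Sander process started from one site.

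\begin{theorem}\label{shapes}
Let $\theta=F^\alpha$ with $4/17<\alpha<1/2$, and fix $\epsilon$ with
\[
0<4\epsilon<\min\{(17\alpha-4)/9,\ (1-2\alpha)/3\}.
\]
For small $F$ the film can be coupled with independent DLA processes $D^1,D^2,\dots$ so that, with probability at least $1-F^{\epsilon/3}$, all but a fraction $F^{\epsilon/3}$ of the islands at dose $\theta$ have the following properties. The island contains a single birth, say the $j$th. Its size $n$ satisfies $F^{4\epsilon}m\le n\le\La^{13}m$. Its successive shapes are $D^j_2,\dots,D^j_n$, up to one lattice isometry.
\end{theorem}

Here $m=F^{-(1-2\alpha)/3}$, so the theorem covers islands of up to nearly $F^{-3/17}$ atoms. The proof adds up relative entropies, which are quadratic in the error of a single attachment. Matching the attachments one at a time would lose this square and give a smaller range.

\begin{proof}
Put $\rho=F^\epsilon\ell$. Since $\theta m^{4/3}=F^{(17\alpha-4)/9}$, we have
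\begin{equation}\label{small}
\theta r^2\lesssim F^{4\epsilon},\qquad mr^2/\rho^2\lesssim F^{2\epsilon},\qquad \rho^2/\ell^2=F^{2\epsilon}.
\end{equation}
Let $n_0=\lceil\La^{13}m\rceil+1$ and $J=\lceil\La^{22}M^2/\ell^2\rceil$. W.o.p.\ there are at most $J$ births by time $t$.

{\em Auxiliary clusters.} Suppose that the $j$th birth, $j\le J$, occurs by time $t$, with the arriving atom at $z_j$. Call this atom and one of the free atoms that it meets the founders, and let $V_j$ initially be their two sites.

A {\em trial} at $j$ starts whenever, after this birth and by time $t$, a ghost carrying a free atom lands in $B(z_j,\rho)$ or steps into it, provided that:
\begin{itemize}
\item the ghost is at distance at least $\La^3r$ from $z_j$;
\item $V_j\subset B(z_j,r)$ and $|V_j|<n_0$;
\item neither $j$ nor the ghost is already engaged in a trial.
\end{itemize}
If several $j$ qualify, take the smallest. The trial follows the ghost, whatever becomes of its atom. It fails if the ghost leaves $B(z_j,2\rho)$. It succeeds if the ghost first reaches a neighbour of $V_j$, and that site is then added to $V_j$.

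When all trials have ended, carry each $V_j$ to $\mathbb Z^2$ by an isometry chosen at its birth, and complete it to $n_0$ sites by independent DLA steps. If the $j$th birth did not occur, use DLA steps throughout. Let $P$ be the joint law of the $J$ resulting histories, and $Q$ that of $J$ independent DLA processes stopped at size $n_0$.

{\em The auxiliary clusters are nearly independent DLA clusters.} Order the trials by their starting times. Before the $i$th, reveal the whole past and the complete course of all earlier trials. Those that are still running involve other ghosts and other clusters. So the ghost of the $i$th trial performs a fresh walk, started at some distance $d$ from $z_j$.

Let $\omega$ be the harmonic measure on the neighbours of $V_j$. Apply (W4) at the starting point and at the exit point from $B(z_j,2\rho)$, and subtract. The probability of success at $x$ is found to be
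\[
\omega(x)\,[\,\mathbb P(\mbox{success})+O(\La r/d)\,].
\]
By (W2), $\mathbb P(\mbox{success})\ge c/\La$. Given success, the new site therefore has a law $p=\omega\,[1+O(\La^2r/d)]$. Its relative entropy obeys
\begin{equation}\label{step}
H(p|\omega)\le\sum_x\omega(x)\Big(\frac{p(x)}{\omega(x)}-1\Big)^2\le C\La^4\frac{r^2}{d^2}.
\end{equation}

To add these errors we use the formula $H(P|Q)=\sup_\phi\{\E_P\phi-\ln\E_Qe^\phi\}$. Fix $\phi$. Let $Z_i$ be the $Q$-expectation of $e^\phi$, given that the histories begin as they do after $i$ trials. A failure leaves $Z_i=Z_{i-1}$. After a success, $Z_i$ is a function of the new site whose $\omega$-average is $Z_{i-1}$. By the same formula, the $p$-average of $\ln Z_i$ is at most $\ln Z_{i-1}+H(p|\omega)$. Summing over the trials, and using Jensen's inequality for the completion, we get
\begin{equation}
H(P|Q)\le\E\sum_{\rm successes}H(p|\omega).
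\end{equation}

For each $j$ there are at most $n_0$ successes. Those that begin with a step have $d\ge\rho-1$, so by Eq.~(\ref{step}) they contribute $\lesssim mr^2/\rho^2$. Landings after a birth are independent of the past at that birth. The trials that begin with a landing thus contribute, on average, at most
\[
C\La^4\theta\sum_{1\le|z|\le\rho}r^2/|z|^2\lesssim\theta r^2 .
\]
By Eq.~(\ref{small}), $H(P|Q)\lesssim JF^{2\epsilon}$.

Marton's inequality \cite{Marton} states that a product measure $Q$ with $J$ factors can be coupled to any $P$ so that the expected number of differing coordinates is at most $[JH(P|Q)/2]^{1/2}$. Sample $D^1,\dots,D^J$ from this coupling, conditionally on the $V_j$. The expected number of $j$ for which the histories $V_j$ and $D^j$ differ is then $\lesssim F^\epsilon M^2/\ell^2$.

{\em Most births are undisturbed.} Call a contact at site $z$ and time $u\le t$ {\em spoiled} if $u>(1-F^\epsilon)t$, or if, among the ghosts other than its own two,
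\begin{itemize}
\item[(i)] one is active in $B(z,6\rho)$ at time $u$; or
\item[(ii)] two are active in $B(z,6\rho)$ at the same moment of $[0,t]$; or
\item[(iii)] one lands in $B(z,\La^3r)$ during $[0,t]$.
\end{itemize}
By the Mecke formula, the other ghosts may be treated as an independent Poisson process. Then (i) has probability at most $C\rho^2F\tau_u\lesssim\rho^2/\ell^2$, and (iii) has probability $\lesssim\theta r^2$.

For (ii), suppose that two ghosts are first active together in the disc at time $s$. With probability at least $c$, both remain in $B(z,7\rho)$ at all times $v\in[s,s+\rho^2]$. Their ages at time $v$ are at most $3\tau_v$. Indeed $\rho^2\le\tau_v$, and either $s\ge v/2$ or $v\le2\rho^2$. The expected number of such pairs is therefore at most
\[
C\rho^{-2}\int_0^{2t}(\rho^2F\tau_v)^2\,dv\lesssim\rho^2/\ell^2 .
\]
By Eqs.~(\ref{scales}) and (\ref{contact}), the expected number of all contacts is $\lesssim M^2/\ell^2$, and that of contacts after $(1-F^\epsilon)t$ is $\lesssim F^\epsilon M^2/\ell^2$. So the expected number of spoiled contacts is $\lesssim F^\epsilon M^2/\ell^2$.

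{\em An undisturbed island equals its auxiliary cluster.} Assume the conclusions of Lemmas~\ref{gas} and \ref{arms} and of Theorem~\ref{density}. Suppose that the contact between the founders of the $j$th birth is not spoiled. By (i), this birth produces exactly two frozen atoms. By (ii), there is no other collision within $5\rho$ of $z_j$ up to time $t$. By Lemma~\ref{arms}, all frozen atoms in $B(z_j,4\rho)$ then belong to this island. The island stays in $B(z_j,r)$ and has fewer than $n_0$ atoms.

We follow the atoms that enter $B(z_j,\rho)$ in order. By (i), none is there at the birth, and by (ii) they come one at a time. None is engaged in a trial elsewhere, since all other births are more than $5\rho$ away. Together with (iii), this shows that each entering atom starts a trial at $j$ or continues its own. During the trial the atom cannot collide or be taken over, by (ii). It therefore freezes exactly when the trial succeeds. By induction, the island equals $V_j$ at all times up to $t$.

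W.o.p.\ every disc of radius $\rho$ receives at least $F^{3\epsilon}m$ landings during $((1-F^\epsilon)t,t]$, since the mean number is about $\pi F^{3\epsilon}m$, a positive power of $1/F$. For our island each such landing starts a trial. So at least $k=\lfloor F^{3\epsilon}m\rfloor-1$ trials at $j$ end by time $t$. Every trial succeeds with conditional probability at least $c/\La$. Hence w.o.p., for every $j$ that has $k$ trials, at least $k/\La^2\ge F^{4\epsilon}m$ of the first $k$ succeed.

Every exceptional island thus contains a spoiled birth or a birth with $V_j\ne D^j$. Markov's inequality and the lower bound in Eq.~(\ref{N}) complete the proof.
\end{proof}

In particular, the islands inherit the DLA dimension, whatever its value. Suppose that $\ln n/\ln{\rm diam}\,D_n\to d_f$ almost surely, and fix $\delta>0$. Consider the events that this ratio for $D^j$ differs from $d_f$ by more than $\delta$ at some $n\ge F^{4\epsilon}m$. They are independent and have a common probability that tends to zero. By Hoeffding's inequality, their frequency among $j\le k$ tends to zero uniformly in $k\ge c\La^{-6}M^2/\ell^2$. The proof above also shows that the numbers of births and of islands are asymptotically equal. So the fraction of islands with $|\ln({\rm mass})/\ln({\rm diameter})-d_f|>\delta$ tends to zero in probability.

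We consider finally the scattering intensity. Let $\eta_t(x)$ be the occupation number of site $x$. For wavevectors $k\in(2\pi/M)\mathbb Z^2\cap(-\pi,\pi]^2$, write $\hat g(k)=M^{-1}\sum_xg(x)e^{ik\cdot x}$. The kinematic intensity per incident atom, and its average around the specular beam, are
\begin{equation}
S(k)=\frac{\E|\hat\eta_t(k)|^2}{\theta},\qquad
\bar S(q)=\frac1{(qM)^2}\sum_{0<|k|\le q}S(k).
\end{equation}
Atoms placed independently at random would give $\bar S\le C$ for all $q$.

\begin{theorem}\label{peak}
{\rm(a)} For $F^{1/2}\le\theta\le\La$ and all $q>0$,
\begin{equation}\label{upper}
\bar S(q)\lesssim\min\{\,1+m(q\ell)^2,\ m,\ q^{-2}\,\}.
\end{equation}
{\rm(b)} For $\La^9F^{1/2}\le\theta\le\theta_*$ and $\La^{11}/\ell\le q\le1/r$, one has $\bar S(q)\asymp m$.

\noindent{\rm(c)} For $\theta_*\le\theta\le\La$, there is a wavenumber $q\gtrsim F^{2/11}$ with
\begin{equation}\label{late}
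\bar S(q)\gtrsim\theta^{-1}e^{-2\theta}F^{-2/11}.
\end{equation}
\end{theorem}

Thus, up to logarithms, the pattern before the islands meet has a dark centre and reaches its maximal height $m$ at the inverse island spacing. It falls again beyond a wavenumber between $m^{-2/3}$ and $m^{-1/2}$. At any fixed dose, $\bar S\lesssim1$ for $q\le F^{1/3}$ and for $q$ of order one, whereas $\bar S\gtrsim F^{-2/11}$ somewhere in the range $F^{2/11}\lesssim q\lesssim F^{1/11}$.

The dark centre comes from the conservation of mass during diffusion, a mechanism familiar from phase separation \cite{Yeung}. For (c) we use a subharmonic test function. Harmonic test functions are used for a single DLA cluster in Ref.~\cite{DJ}.

\begin{proof}
Let $f_t(x)$ indicate a free atom at $x$. Put $\langle g,\eta\rangle=\sum_xg(x)\eta(x)$ and $\Delta g(x)=\frac14\sum_{y\sim x}[g(y)-g(x)]$. All four neighbours of a free atom are vacant, so no jump is ever blocked. The drift of $\langle g,\eta_t\rangle$ is therefore exactly $F\langle g,1-\eta_t\rangle+\langle\Delta g,f_t\rangle$. If $\sum_xg(x)=0$, it follows that
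\begin{equation}\label{mart}
e^{Ft}\langle g,\eta_t\rangle-\int_0^te^{Fs}\langle\Delta g,f_s\rangle\,ds
\quad\mbox{is a martingale.}
\end{equation}

(a) Take $g=e^{ik\cdot x}/M$ with $k\ne0$. Then $\Delta g=-\lambda_kg$, where $|k|^2/\pi^2\le\lambda_k\le|k|^2/4$. With $W(x)=\int_0^te^{-F(t-s)}f_s(x)\,ds$, Eq.~(\ref{mart}) gives
\begin{equation}
\hat\eta_t(k)=-\lambda_k\hat W(k)+\xi_k,\qquad
\E|\xi_k|^2\le\theta+2\lambda_k\,\E W(0).
\end{equation}
The two terms in the last bound are the quadratic variations due to landings and to jumps.

Always $W(0)\le t$, and w.o.p.\ $W(0)$ is at most the total time $Y$ that active ghosts spend at the origin before $t$. Now $Y$ is a sum over a Poisson process, with mean at most $F\int_0^t\tau_s\,ds\lesssim m$. Its variance is at most $C\La\,\E Y$, because an active ghost at the origin spends a further expected time of at most $C\La$ there while active. Hence $\E W(0)\lesssim m$ and $\E W(0)^2\lesssim m^2$. Parseval's identity for $W$ and translation invariance give
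\[
\bar S(q)\le C\big[1+\theta^{-1}q^2\big(\E W(0)+\E W(0)^2\big)\big]\lesssim1+m(q\ell)^2 .
\]
Parseval's identity for $\eta_t$ gives $\bar S(q)\le q^{-2}$.

It remains to show that $\bar S(q)\lesssim m$ for $1/\ell\le q\le1$. Let $n(x)$ count the atoms in the square of side $a=\lfloor1/q\rfloor$ with corner $x$. For $|k|\le q$, the sum of $e^{ik\cdot y}$ over such a square has modulus at least $a^2/2$. So, by Lemma~\ref{gas}(c), w.o.p.
\[
\frac{a^4}4\sum_{|k|\le q}|\hat\eta_t(k)|^2\le\sum_xn(x)^2\le\La^{13}m\,a^2\sum_x\eta_t(x).
\]
Taking expectations proves the claim.

(b) W.o.p.\ the number of atoms lies between $\theta M^2/2$ and $2\theta M^2$. Also w.o.p., at most $2F\tau_tM^2=2\La^{10}\theta M^2/m^2$ of them are free. Since $m\ge\La^6$, at least $\theta M^2/3$ atoms belong to islands.

Put $L=\lfloor qM/10\rfloor$ and $\psi(k)=\prod_{i=1,2}\big(1-M|k_i|/(2\pi L)\big)_+$. Then $0\le\psi\le1$, and $\psi$ vanishes for $|k|>q$. The function $M^{-2}\sum_k\psi(k)e^{ik\cdot x}$ is a product of two Fej\'er kernels. It is non-negative, and is at least $cq^2$ for $|x|\le1/q$. Every island $I$ has diameter at most $r\le1/q$. By the Cauchy--Schwarz inequality and Eq.~(\ref{N}), w.o.p.
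\[
\sum_k\psi(k)|\hat\eta_t(k)|^2\ge cq^2\sum_I|I|^2\ge c\La^{-21}(qM)^2\theta m .
\]
The term $k=0$ is at most $4\theta^2M^2\le4\La^{-22}(qM)^2\theta m$, so it can be removed. Thus $\bar S(q)\gtrsim m$, and (a) supplies the opposite bound.

(c) Let starred quantities refer to dose $\theta_*$. Let $T(x)$ be the mean time that a walk from $x$ takes to hit the set $\Phi$ of sites frozen at time $t_*$, and let $\bar T$ be its spatial average.

W.o.p.\ we have $\max T\le C\La^7\ell_*^2$, by Lemma~\ref{gas}(a) and (W2). By Theorem~\ref{density}, at most $CM^2/\La$ sites lie within $\La^{-11}\ell_*$ of $\Phi$, so that $\bar T\ge c\La^{-22}\ell_*^2$. Put $g=\bar T-T$. Since $T=0$ on $\Phi$, the counts of atoms made in (b) give
\[
\langle g,\eta_{t_*}\rangle\ge\theta_*M^2\big(\tfrac12\bar T-2\La^{10}m_*^{-2}\max T\big)\gtrsim\theta_*\ell_*^2M^2 .
\]
Condition on a configuration at time $t_*$ for which these bounds hold.

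Off $\Phi$ we have $\Delta g=1$, and no later free atom can lie on $\Phi$. So $\langle\Delta g,f_s\rangle\ge0$ for all $s\ge t_*$, however the islands grow and merge. Equation~(\ref{mart}), started at $t_*$, gives
\begin{equation}\label{memory}
\E\big[\langle g,\eta_t\rangle\mid\eta_{t_*}\big]\gtrsim e^{-\theta}\theta_*\ell_*^2M^2 .
\end{equation}
On the other hand $\hat g(0)=0$, and
\[
\sum_k(\ell_*^{-2}+\lambda_k)|\hat g(k)|^2=\ell_*^{-2}\sum_xg(x)^2+\sum_xT(x)\lesssim\ell_*^2M^2 .
\]
Apply the Cauchy--Schwarz inequality to Eq.~(\ref{memory}) and remove the conditioning. The result is
\begin{equation}
\theta\sum_{k\ne0}\frac{S(k)}{\ell_*^{-2}+\lambda_k}\gtrsim e^{-2\theta}\theta_*^2\ell_*^2M^2 .
\end{equation}
Split the sum at the $O(\La)$ radii $q_i=2^i/\ell_*$, $i\ge0$, needed to cover all wavevectors. The left-hand side is at most $C\theta M^2\sum_i\bar S(q_i)$. Since $\ell_*\asymp F^{-2/11}$ and $\theta_*^2\ell_*^2\asymp F^{-2/11}$, one of the $q_i$ satisfies Eq.~(\ref{late}).
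\end{proof}

To conclude, the DLA character of the individual islands and the scattering peak, which Ref.~\cite{CC} inferred from 13 seeded clusters, follow in the limit of small flux from deposition, diffusion and sticking alone. The exponents $4/11$ and $1/3$ in Eq.~(\ref{Nmax}) are the values of $2/(4+d_f)$ at $d_f=3/2$ and $d_f=2$. The scaling prediction \cite{VPTW} is thus confirmed to the full precision with which the DLA dimension is rigorously known. We have not determined that dimension or the exact value of $\chi$. The coupling with DLA stops at $\theta\asymp F^{4/17}$, where $\theta r^2\asymp1$ and we can no longer rule out atoms landing between the branches of an island. We have also not treated the sticking probabilities below one that Ref.~\cite{CC} uses to mimic annealing. In that case atoms are reflected from the islands, and the comparison with freely moving ghosts would have to be modified.

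\end{document}
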